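\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\title{Poincar\'e profiles characterise embeddings into hyperbolic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{definition}[equation]{Definition}

\DeclareMathOperator{\Cone}{Con}
\DeclareMathOperator{\Confdim}{Confdim}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\load}{load}
\DeclareMathOperator{\capa}{cap}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\bdry}{\partial_\infty}
\newcommand{\pcrit}{p_{\Lambda}}

\begin{document}

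\begin{abstract}
We prove that a finitely generated group coarsely embeds into a hyperbolic group if and only if the critical exponent $\pcrit$ of its Poincar\'e profiles is finite. This answers a question of Hume and Mackay. In particular, a group admitting a regular map to a hyperbolic group also admits a coarse embedding into one.

For an arbitrary bounded degree graph $X$, we show that $\pcrit(X)<n$ implies the existence of a regular map $X\to\HH^{n+1}$; the condition $\pcrit(X)\leq n$ is known to be necessary. Moreover, $\pcrit(X)$ is the infimum of the conformal dimensions $\Confdim(Z)\geq1$ of those Ahlfors regular spaces $Z$ whose hyperbolic cone receives a regular map from $X$. We also characterise the bounded degree graphs which coarsely embed into real hyperbolic spaces.
\end{abstract}

\maketitle

\section{Introduction}

By the embedding theorem of Bonk and Schramm \cite{BS00}, a bounded degree graph embeds quasi-isometrically into some real hyperbolic space exactly when it is Gromov hyperbolic. Many more graphs embed coarsely or regularly. Among them are the Cayley graphs of all finitely generated subgroups of hyperbolic groups, of virtually nilpotent groups \cite{Ass83}, and of groups hyperbolic relative to virtually nilpotent subgroups \cite{DY05}.

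The study of this larger class has proceeded mainly through obstructions: separation profiles \cite{BST12}, fat bigons \cite{HS17}, homological filling functions \cite{KP20} and Poincar\'e profiles \cite{HMT20,HMT22}. Complete answers are known for some families, notably for amenable groups by work of Tessera \cite{Tes20}. Hume and Mackay \cite{HM25} study a numerical obstruction, the critical exponent $\pcrit$ of the Poincar\'e profiles. They show that for several classes of hyperbolic spaces it equals the conformal dimension of the boundary, and they ask for a finitely generated group with $\pcrit<\infty$ which admits no regular map to a real hyperbolic space \cite[Question 1.10(ii)]{HM25}.

We show that no such group exists, and no such graph. An upper bound on a single Poincar\'e profile suffices to construct the map, and to construct a boundary of essentially optimal dimension for its target. For groups, the map can be upgraded to a coarse embedding. So one number decides whether a finitely generated group coarsely embeds into a hyperbolic group.

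\subsection{Main concepts}
Throughout, $X=(V,E)$ is a connected graph with all degrees at most $\Delta$. A finitely generated group is identified with one of its Cayley graphs.

\begin{definition}[\cite{HMT20,HM25}]
Let $p\in[1,\infty)$. For a finite graph $\Gamma$ with $|\Gamma|\geq2$ vertices, let $h^p(\Gamma)$ be the minimum of $\|\nabla f\|_p/\|f\|_p$ over non-zero functions $f$ of sum zero on the vertices, where $|\nabla f|(xy)=|f(x)-f(y)|$ for each edge $xy$. The \emph{$L^p$-Poincar\'e profile} and the \emph{critical exponent} of $X$ are
\begin{align*}
\Lambda^p_X(r)&=\sup\{|\Gamma|\,h^p(\Gamma):\Gamma\leq X,\ 2\leq|\Gamma|\leq r\},\\
\pcrit(X)&=\inf\{p\geq1:\Lambda_X^p(r)\lesssim r^{1-1/p}\}\in[1,\infty].
\end{align*}
\end{definition}

Here $f\lesssim g$ means that $f(r)\leq Cg(Cr+C)+C$ for some $C$ and all $r$.

A Lipschitz map $\Phi$ from $V$ to a metric space is \emph{regular} if preimages of unit balls have uniformly bounded cardinality; we then say that $X$ \emph{regularly embeds} in that space. It is a \emph{coarse embedding} if $d(\Phi x,\Phi y)\to\infty$ uniformly as $d_X(x,y)\to\infty$. Coarse embeddings are regular.

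For a compact Ahlfors regular space $Z$, let $\Confdim(Z)$ be the infimum of the dimensions of Ahlfors regular spaces quasisymmetric to $Z$, and let $\Cone(Z)$ be the hyperbolic cone of \cite{BS00}. When $Z\subset\R^n$, this cone is quasi-isometric to the subset $Z\times(0,1]$ of the upper half-space $\HH^{n+1}=\R^n\times(0,\infty)$. We need three known facts about profiles.

\begin{theorem}\label{thm:known}\leavevmode
\begin{enumerate}
\item \cite{HMT20} If $X$ regularly embeds in a bounded degree graph $Y$, then $\Lambda^p_X\lesssim\Lambda^p_Y$ for all $p$, so $\pcrit(X)\leq\pcrit(Y)$. In particular, $\pcrit$ makes sense for spaces quasi-isometric to bounded degree graphs.
\item \cite[Corollary 2.3]{HM25} If $p>\pcrit(X)$, then $\Lambda^p_X(r)\lesssim r^{1-1/p}$.
\item \cite{HMT22}, see \cite[Theorem 1.6]{HM25}. If $Z$ is compact and Ahlfors regular, then $\pcrit(\Cone(Z))\leq\max\{1,\Confdim(Z)\}$. In particular, $\pcrit(\HH^{n+1})\leq n$ for $n\geq1$.
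\end{enumerate}
\end{theorem}

\subsection{Results on regular maps}
By Theorem~\ref{thm:known}, a regular map $X\to\HH^{n+1}$ forces $\pcrit(X)\leq n$. Our first theorem is the converse, up to the endpoint.

\begin{theorem}\label{thm:regular}
If $n$ is an integer and $\pcrit(X)<n$, then $X$ regularly embeds in $\HH^{n+1}$. Hence $X$ regularly embeds in some real hyperbolic space if and only if $\pcrit(X)<\infty$.
\end{theorem}

When $\pcrit(X)$ is not an integer, this determines the least possible dimension of the target. The strict inequality cannot be dropped in general. Lazarovich and Le Coz \cite{LL25} give a hyperbolic group of conformal dimension $1$ with superlogarithmic separation profile, and such a group has $\pcrit=1$ but admits no regular map to $\HH^2$.

The closest earlier result we know is due to Benjamini, Schramm and Tim\'ar: if $\Lambda^1_X$ is bounded, then $X$ regularly embeds in the $3$-regular tree \cite[Theorem 2.1]{BST12}. Their proof uses the theory of treewidth. Theorem~\ref{thm:regular} can also be viewed as a converse to results which derive analytic estimates from sphere packings, such as \cite{BS13,Lee18}.

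The construction controls the fractal dimension of the target as well. As a result, the critical exponent of every graph, hyperbolic or not, can be expressed through conformal dimension.

\begin{theorem}\label{thm:confdim}
We have
\[
\pcrit(X)=\inf_Z\ \Confdim(Z),
\]
where $Z$ ranges over the compact Ahlfors regular spaces with $\Confdim(Z)\geq1$ such that $X$ regularly embeds in $\Cone(Z)$. The infimum is unchanged if $Z$ is required to be a self-similar carpet as in Definition~\ref{def:carpet}.
\end{theorem}

Here the space $Z$ varies. We do not discuss the separate question of equality in Theorem~\ref{thm:known}(3) for a fixed $Z$.

\begin{corollary}
Let $n\geq2$. Every hyperbolic group $G$ with $\Confdim(\bdry G)<n$ regularly embeds in $\HH^{n+1}$. Every bounded degree graph which excludes some finite graph as a minor regularly embeds in $\HH^4$.
\end{corollary}
\begin{proof}
The first statement follows from Theorems~\ref{thm:known}(3) and~\ref{thm:regular}. For the second, Biswal, Lee and Rao \cite{BLR10} show that the spectral gap $h^2(\Gamma)^2$ of a finite graph of bounded degree with an excluded minor is $O(1/|\Gamma|)$. Thus $\pcrit\leq2$.
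\end{proof}

\subsection{Results on coarse embeddings}
For distinct $x,y\in V$, set
\[
\capa_p(x,y)=\inf\{\|\nabla g\|_p^p : g:V\to[0,1],\ g(x)=1,\ g(y)=0\}.
\]
We say that $X$ has \emph{vanishing $p$-capacity} if $\capa_p(x,y)\to0$ uniformly as $d_X(x,y)\to\infty$. This property persists when $p$ increases.

\begin{theorem}\label{thm:coarse}
The graph $X$ coarsely embeds in some real hyperbolic space if and only if $\pcrit(X)<\infty$ and $X$ has vanishing $p$-capacity for some $p\in(1,\infty)$. If both $\pcrit(X)$ and $p$ are less than an integer $n$, then $X$ coarsely embeds in $\HH^{2n+1}$.
\end{theorem}

The second condition is needed. For each $d$, double the rooted binary tree of depth $d$ along its leaves, and attach these doubles to distinct vertices of a ray. The resulting graph folds onto a tree, so it has $\pcrit=1$. However, for each $p>1$ the $p$-capacity between the two roots of a double is bounded below independently of $d$. For groups, the second condition turns out to be automatic.

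\begin{theorem}\label{thm:groups}
For a finitely generated group $G$, the following are equivalent:
\begin{enumerate}
\item $\pcrit(G)<\infty$;
\item $G$ regularly embeds in a real hyperbolic space;
\item $G$ coarsely embeds in a real hyperbolic space;
\item $G$ coarsely embeds in a hyperbolic group.
\end{enumerate}
If $\pcrit(G)$ is less than an integer $n$, then $G$ coarsely embeds in $\HH^{2n+1}$.
\end{theorem}

Uncountably many groups satisfy these conditions, as the examples of Kropholler and Vankov \cite{KV20} show. In the other direction, every obstruction to coarsely embedding a group in a hyperbolic group now gives information about all of its profiles $\Lambda^p$, $p<\infty$.

\begin{corollary}
Let $G$ be a finitely generated group which either is amenable and not virtually nilpotent, or has exponential growth and linear divergence. Then $\pcrit(G)=\infty$.
\end{corollary}
\begin{proof}
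Condition (4) fails, by \cite{Tes20} and \cite{HS17} respectively.
\end{proof}

The criterion also produces embeddings. The Bonk--Schramm theorem requires a space of bounded growth at some scale, whereas the next result constrains only an orbit.

\begin{theorem}\label{thm:action}
Let a finitely generated group $G$ act by isometries on a geodesic Gromov hyperbolic space $Y$, not necessarily proper. Suppose that for some $o\in Y$ the cardinality of $\{g\in G:d(o,go)\leq R\}$ is bounded by an exponential function of $R$. Then $G$ coarsely embeds in a hyperbolic group.
\end{theorem}

\subsection{Outline}
Profiles involve only uniform measures on subgraphs. In Section~\ref{sec:measures} we use an obstacle problem to show that, for $p>\pcrit(X)$, every measure on $X$ with small atoms can be cut into small pieces with bounded $p$-energy. This is an $L^p$ counterpart of the theorem of Dvo\v r\'ak and Norin comparing separation with treewidth \cite{DN19}; see also \cite{Hum26}.

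In Sections~\ref{sec:refine} and~\ref{sec:regular} we build a map to $\R^n$ one scale at a time, keeping the energy over each cube bounded. Rescaling by $\lambda$ multiplies energy by $\lambda^p$ but supplies $\lambda^n$ times as many cubes. The cutting result lets us distribute the energy among these cubes. The scale at which the energy at a vertex becomes large determines its height in $\HH^{n+1}$. Section~\ref{sec:coarse} adds $n$ further coordinates to obtain coarse embeddings, and Section~\ref{sec:actions} proves Theorem~\ref{thm:action}.

Several tools are borrowed. Truncation is due to Maz'ya \cite{Maz11}, and radial projection towards a skeleton to Federer and Fleming \cite{FF60}. Maps built as sums over scales go back to Assouad \cite{Ass83}; see David and Semmes \cite{DS00} for regular maps of snowflakes. The Lov\'asz local lemma was used to embed graphs of polynomial growth by Krauthgamer and Lee \cite{KL07} and by Bernshteyn and Yu \cite{BY23}.

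\subsection{Notation}
Write $\cE(f)=\|\nabla f\|_p^p$, and let $\cE_W(f)$ be the same sum restricted to edges with both ends in $W\subset V$. If $f$ is defined on $W$ and $x\in W$, then $Df(x)$ is the maximum of $|f(x)-f(y)|$ over neighbours $y\in W$ of $x$, or $0$ if there are none. Thus $\|Df\|_p^p\leq2\cE_W(f)$.

We use the supremum norm on $\R^n$. A \emph{unit cube} is a set $q=a+[0,1)^n$ with $a\in\Z^n$. We put $q^+=a+[-1,2)^n$ and $\psi_q=\max\{0,1-\dist(\cdot,q)\}$. The function $\psi_q$ is $1$-Lipschitz, equals $1$ on $q$ and vanishes off $q^+$. Each point lies in $3^n$ of the sets $q^+$. Finally, $\Sigma\subset\R^n$ is the set of points having an integer coordinate.

We use the local lemma in the following form \cite{EL75}. Suppose that finitely many events each have probability at most $1/(4d)$, where $d\geq1$, and that each is mutually independent of all but at most $d$ of the others. Then with positive probability none of them occurs.

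\section{Cutting arbitrary measures}\label{sec:measures}

In this section we fix $p>\pcrit(X)$, and constants may depend on $X$ and $p$. By Theorem~\ref{thm:known}(2), there is $A$ such that
\begin{equation}\label{eq:hyp}
h^p(\Gamma)^p\leq A/|\Gamma|\qquad\text{for all finite }\Gamma\leq X\text{ with }|\Gamma|\geq2 .
\end{equation}
We first replace the test functions in \eqref{eq:hyp} by bounded ones.

\begin{lemma}\label{lem:balanced}
There is $c_0\in(0,1)$ such that every finite $W\subset V$ with $|W|\geq2$ carries a function $g:W\to[0,1]$ with $\cE_W(g)\leq1$ and $\sum_{x\in W}(g(x)-a)^2\geq c_0|W|$ for all $a\in\R$.
\end{lemma}
\begin{proof}
Put $r=|W|$ and $A_1=4^p(2^pA+2)$. We claim that some $f:W\to[0,1]$ satisfies
\begin{equation}\label{eq:trunc}
0<|\{f>0\}|\leq r/2,\qquad r\,\cE_W(f)+|\{f>0\}|\leq A_1|\{f=1\}|.
\end{equation}
Take a minimiser $f_0$ for the Poincar\'e constant of the subgraph induced on $W$, and a median $m$ of $f_0$. Since $\|f_0\|_p\leq2\|f_0-m\|_p$, either the positive or the negative part of $f_0-m$ is a non-zero function $u\geq0$ with $r\cE_W(u)\leq2^pA\|u\|_p^p$. Its support has at most $r/2$ points. For $k\in\Z$ let $u_k=\min\{1,\max\{0,2^{-k}u-1\}\}$. Then
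\begin{gather*}
\sum_k2^{kp}\cE_W(u_k)\leq\cE_W(u),\qquad \sum_k2^{kp}|\{u_k>0\}|\leq2\|u\|_p^p,\\
\sum_k2^{kp}|\{u_k=1\}|\geq4^{-p}\|u\|_p^p .
\end{gather*}
Hence some non-zero $u_k$ satisfies \eqref{eq:trunc}.

Now start with $g=0$ and repeat the following step while $|\{g>0\}|<r/4$. The set $W'=\{g<1\}$ has more than $3r/4$ points, so at least two. Apply the claim to $W'$ to obtain $f$, and replace $g$ by $\max\{g,f\}$ on $W'$. The gradient does not increase on edges from $W'$ to $\{g=1\}$, so $\cE_W(g)$ grows by at most $\cE_{W'}(f)$. The set $\{g=1\}$ gains exactly $|\{f=1\}|\geq1$ points. Thus the process terminates, and it preserves the inequality
\[
r\,\cE_W(g)+|\{g>0\}|\leq2A_1|\{g=1\}|.
\]
At the end, $r/4\leq|\{g>0\}|\leq3r/4$. Therefore $|\{g=0\}|\geq r/4$, $|\{g=1\}|\geq r/(8A_1)$ and $\cE_W(g)\leq2A_1$. The function $g/(2A_1)$ is as required.
\end{proof}

The next proposition passes from uniform measures on subgraphs to arbitrary measures, with test functions defined on all of $X$.

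\begin{proposition}\label{prop:weighted}
There is $c_1>0$ such that for every probability measure $\mu$ on $V$ with all atoms of mass at most $1/3$, some $g:V\to[0,1]$ has $\cE(g)\leq1$ and $\Var_\mu(g)\geq c_1$.
\end{proposition}
\begin{proof}
It suffices to treat a finite set $Y\subset V$, the energy $\cE_Y$, and a probability measure $\mu$ on $Y$ with atoms at most $1/2$. Indeed, one can then exhaust $V$ by finite sets, use the normalised restrictions of the measure, and take a pointwise subsequential limit of the resulting functions.

Put $c=c_0/(2\Delta+2)$ and define $\kappa>0$ by $2\kappa^{1/p}p^{1-1/p}=c/2$. For $s\in[0,1]$ consider the convex functional
\[
J_s(u)=\frac{\kappa}{p}\,\cE_Y(u)+s\sum_{x\in Y}u(x)-\int u\,d\mu,\qquad u\in[0,1]^Y .
\]
The set of pairs $(s,u)$ such that $u$ minimises $J_s$ is compact and has a non-empty convex fibre over each $s$, so it is connected. It contains $(0,\mathbf 1)$ and $(1,\mathbf 0)$. We may therefore fix such a pair with $\int u\,d\mu=1/2$. As $J_s(u)\leq J_s(\mathbf 0)=0$, we have $\cE_Y(u)\leq p/\kappa$.

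We will find $v:Y\to[0,1]$ with
\begin{equation}\label{eq:goal}
\cE_Y(v)^{1/p}\leq1+(p/\kappa)^{1/p},\qquad \Var_\mu(v)\geq c/32,
\end{equation}
which proves the proposition after rescaling. If $\Var_\mu(u)\geq c/32$, take $v=u$. Assume from now on that $\Var_\mu(u)<c/32$, so that $\mu(u\in\{0,1\})<1/4$.

For adjacent $x,y\in Y$ let $\theta(x,y)=\kappa\,|u(x)-u(y)|^{p-1}\operatorname{sign}(u(x)-u(y))$, and set
\[
\nu(x)=\mu(x)-\sum_{y\in Y,\,y\sim x}\theta(x,y).
\]
Then $\sum_x\nu(x)=1$, and the derivative of $J_s$ in the variable $u(x)$ is $s-\nu(x)$. By minimality, $\nu\geq s$ on $U=\{u>0\}$ and $\nu\leq s$ on $\{u<1\}$.

If $u(x)=1$, or if $u$ vanishes at $x$ and at all its neighbours in $Y$, then $\nu(x)\leq\mu(x)$. Such vertices contribute at most $1/4$ to $\sum_x\nu(x)$. There are at most $(\Delta+1)|U|$ other vertices, and each has $\nu(x)\leq s$. Hence $s|U|\geq1/(2\Delta+2)$. Also $\mu(U)>3/4$, so $|U|\geq2$.

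Let $g:U\to[0,1]$ be given by Lemma~\ref{lem:balanced}. For $a\in[0,1]$, the function $f=(g-a)^2$ has $\cE_U(f)\leq2^p$. Since $\theta(x,y)\geq0$ when $x\in U$ and $y\notin U$,
\[
\mu(x)\geq s+\sum_{y\in U,\,y\sim x}\theta(x,y)\qquad(x\in U).
\]
Multiply by $f(x)$, sum over $U$, and use the antisymmetry of $\theta$ and H\"older's inequality:
\[
\int_Uf\,d\mu\ \geq\ sc_0|U|-\kappa\,\cE_Y(u)^{1-1/p}\cE_U(f)^{1/p}\ \geq\ c-2\kappa^{1/p}p^{1-1/p}=\frac c2 .
\]
So, extending $g$ by zero, we have $\Var_\mu(g)\geq c/2$.

Take $v=ug$. Since $\|2v-g\|_{L^2(\mu)}\leq2\Var_\mu(u)^{1/2}\leq\sqrt{c/8}$, we get $\Var_\mu(2v)\geq c/8$. On edges inside $U$ we have $|\nabla v|\leq|\nabla u|+|\nabla g|$, and on all other edges $|\nabla v|\leq|\nabla u|$. This gives \eqref{eq:goal}.
\end{proof}

We will use this through the following corollary. It is important that $L$ does not depend on $\eta$.

\begin{corollary}\label{cor:partition}
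For every $\epsilon\in(0,1)$ there is an integer $L$, and for every $\eta>0$ there is then $M$, with the following property. Let $\mu$ be a measure on $V$ of total mass at most $1$, with all atoms at most $\epsilon/3$. Then there are $\phi_1,\dots,\phi_L:V\to[0,1]$ with $\sum_i\phi_i=1$ and $\cE(\phi_i)\leq M$, such that the sets $A_i=\{\phi_i=1\}$ satisfy
\[
\mu(A_i)\leq\epsilon\quad(1\leq i\leq L),\qquad \mu\Big(V\setminus\bigcup_iA_i\Big)\leq\eta .
\]
\end{corollary}
\begin{proof}
Put $c_2=c_1/4$, $L=\lceil1/(c_2\epsilon)\rceil$ and $N=\lceil L/\eta\rceil$. Let $\mu'$ and $g$ be a measure and a function as in Proposition~\ref{prop:weighted}, and let $a=\int g\,d\mu'$. The positive and negative parts of $g-a$ both have integral at least $c_1/2$. So $\{g\geq a+c_2\}$ and $\{g\leq a-c_2\}$ both have measure at least $c_2$. Divide $[a-c_2,a+c_2]$ into $N$ equal intervals. The interior of one of them has preimage of measure at most $1/N$. Truncating $g$ to this interval and rescaling gives $g':V\to[0,1]$ with
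\[
\cE(g')^{1/p}\leq N/c_2,\qquad \mu'(g'=0),\ \mu'(g'=1)\geq c_2,\qquad \mu'(0<g'<1)\leq1/N .
\]

Begin with the single function $\phi_1=1$. While some $A_i$ has $\mu(A_i)>\epsilon$, let $\mu'$ be the normalised restriction of $\mu$ to $A_i$, and replace $\phi_i$ by the two functions $\phi_ig'$ and $\phi_i(1-g')$. The sets $A_i$ stay disjoint, and each new one has measure greater than $c_2\epsilon$. So the process stops with at most $L$ functions; add zero functions if necessary. Each step removes mass at most $1/N$ from $\bigcup_iA_i$, and the product rule gives $\cE(\phi_i)^{1/p}\leq LN/c_2$.
\end{proof}

\section{Refining maps to Euclidean space}\label{sec:refine}

In this section and the next we fix an integer $n\geq2$ and an exponent $p$ with
\begin{equation}\label{eq:p}
\max\{\pcrit(X),n-1\}<p<n .
\end{equation}
For $W\subset V$, a map $F:W\to\R^n$ and a weight $\rho:W\to[0,\infty)$, define
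\[
\load(F,\rho)=\sup_q\sum_{x\in F^{-1}(q)}\rho(x)^p ,
\]
where $q$ ranges over the unit cubes. The following proposition is the inductive step of the construction.

\begin{proposition}\label{prop:refine}
There is an integer $C_0\geq 1$, depending only on $n$ and $p$, such that for every integer $\lambda\geq2$ and every $\tau\in(0,\frac12]$ there is $K_0$ with the following property. Suppose that $K\geq K_0$, that $F:W\to\R^n$ is bounded, that $DF\leq\rho\leq1$, and that $\load(F,\rho)\leq K$. Then there are $F':W\to\R^n$ and $\rho':W\to[0,\infty)$ with
\begin{enumerate}
\item $|\lambda^{-1}F'-F|\leq C_0$ and $\dist(\lambda^{-1}F',\Sigma)\leq\tau$;
\item $\rho'\geq DF'$ and $\rho'\geq2\lambda\rho$;
\item $\load(F',\rho')\leq C_0\lambda^{p-n}\tau^{-1}K$.
\end{enumerate}
\end{proposition}

The proof perturbs $F$ at random and then pushes it towards $\Sigma$. We describe the push first. Let $m(z)$ be the centre of the unit cube containing $z$, and let $r(z)=2|z-m(z)|\in[0,1]$. This is twice the distance from $z$ to the set of centres. When $r=r(z)>0$, put
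\[
T(z)=m(z)+\frac{\vartheta(r)}{r}\,(z-m(z)),\qquad \vartheta(r)=1-\tau+\tau r^{n-p}.
\]
The map $T$ fixes $\Sigma$ pointwise, sends each punctured unit cube into itself, and takes values within $\tau$ of $\Sigma$.

\begin{lemma}\label{lem:push}
Whenever $r(z),r(z')>0$, we have $|T(z)-T(z')|\leq6|z-z'|/r(z)$. The image under $T$ of the measure $r(z)^{-p}dz$ has density at most $2^n/((n-p)\tau)$.
\end{lemma}
\begin{proof}
The local Lipschitz constant of $T$ is at most $2/r+\vartheta'(r)\leq3/r$. If $|z-z'|\leq r(z)/4$, then $r\geq r(z)/2$ along the segment from $z$ to $z'$, and the inequality follows. Otherwise, since $T$ moves points by at most $1/2$,
\[
|T(z)-T(z')|\leq|z-z'|+1\leq5|z-z'|/r(z).
\]
On a unit cube, Lebesgue measure is the product of $nr^{n-1}dr$ with a probability measure on directions. The density bound follows from $\vartheta\geq1/2$ and
\[
r^{-p}\,nr^{n-1}dr=\frac{1}{(n-p)\tau\vartheta^{n-1}}\;n\vartheta^{n-1}d\vartheta.\qedhere
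\]
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:refine}]
We use parameters $\delta,\epsilon,\eta\in(0,1)$ with $\eta\leq\epsilon$, to be fixed at the end in terms of $n,p,\lambda,\tau$. Let $L$ and $M$ be given by Corollary~\ref{cor:partition}, and set
\[
K_0=\max\{3/\epsilon,\ 2M(3^nL)^p/\eta\}.
\]

\smallskip\noindent\textbf{The random map.}
Only finitely many unit cubes $q$ have $F^{-1}(q^+)\neq\emptyset$. For each of them, consider the measure which gives mass $\rho(x)^p/(3^nK)$ to every $x\in F^{-1}(q^+)$. Its total mass is at most $1$ and its atoms are at most $\epsilon/3$. Corollary~\ref{cor:partition} provides functions $\phi_{q,i}$ and sets $A_{q,i}$. Let $\xi_{q,i}$ be independent uniform points of $[0,1]^n$, and define
\[
\xi_q(x)=\sum_{i=1}^L\phi_{q,i}(x)\,\xi_{q,i}\in[0,1]^n,\qquad
\widetilde F(x)=F(x)+\sum_q\psi_q(F(x))\,\xi_q(x).
\]
Then $|\widetilde F-F|\leq3^n$. For adjacent $x,y\in W$, the difference between the $q$th summands at $x$ and at $y$ is
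\[
\big(\psi_q(F(x))-\psi_q(F(y))\big)\xi_q(y)+\psi_q(F(x))\big(\xi_q(x)-\xi_q(y)\big).
\]
It follows that $D\widetilde F\leq\omega$, where $\omega$ is the deterministic function
\[
\omega=3^{n+1}\rho+\sigma,\qquad \sigma(x)=\sum_{q:\,F(x)\in q^+}\ \sum_{i=1}^L D\phi_{q,i}(x).
\]
By Minkowski's inequality, $\load(F,\sigma)\leq2M(3^nL)^p\leq\eta K$.

Call $x\in W$ \emph{good} if $x\in\bigcup_iA_{q,i}$ for every $q$ with $F(x)\in q^+$, and \emph{bad} otherwise. Call two good vertices \emph{linked} if they lie in a common set $A_{q,i}\cap F^{-1}(q^+)$. If $x,y$ are good and not linked, then $\widetilde F(x)$ and $\widetilde F(y)$ are independent.

For the cube $q$ containing $F(x)$ we have $\psi_q(F(x))=1$. Some $\phi_{q,i}(x)$ is at least $1/L$, and it equals $1$ if $x$ is good. Conditioning on all variables other than this $\xi_{q,i}$, we see that the law of $\widetilde F(x)$ has density at most $L^n$, and at most $1$ if $x$ is good. In particular, almost surely $r(\widetilde F(x))>0$ for all $x$, and we may define
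\[
F'(x)=\lambda\,T(\widetilde F(x)),\qquad \rho'(x)=\frac{6\lambda\,\omega(x)}{r(\widetilde F(x))}.
\]
Properties (1) and (2) hold by Lemma~\ref{lem:push}, provided $C_0\geq3^n+1$.

\smallskip\noindent\textbf{The load on one cube.}
Fix a unit cube $q'$, let $q_0$ be the unit cube containing $\lambda^{-1}q'$, and let $W_0=\{x\in W:\dist(F(x),q_0)\leq3^n\}$. There is $C_1=C_1(n,p)$ such that, for every good vertex $x$,
\begin{equation}\label{eq:masses}
\sum_{y\in W_0}\omega(y)^p\leq C_1K,\quad
\sum_{\substack{y\in W_0\\ y\text{ bad}}}\omega(y)^p\leq C_1\eta K,\quad
\sum_{\substack{y\in W_0\\ y\text{ linked to }x}}\omega(y)^p\leq C_1\epsilon K .
\end{equation}
Indeed, over the $F$-preimage of one unit cube, the corresponding sums of $\rho^p$ are at most $K$, $9^n\eta K$ and $9^n\epsilon K$, while the sum of $\sigma^p$ is at most $\eta K$. The number of such preimages meeting $W_0$ is bounded in terms of $n$.

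Let $w(z)=r(z)^{-p}$ if $\lambda T(z)\in q'$, and $w(z)=0$ otherwise. Then $w$ vanishes off $q_0$, and Lemma~\ref{lem:push} gives
\[
\int w\,dz\leq\beta:=\frac{2^n}{(n-p)\tau\lambda^n}.
\]
The sum of $\rho'(x)^p$ over those $x$ with $F'(x)\in q'$ equals $(6\lambda)^pI$, where
\[
I=\sum_{x\in W_0}\omega(x)^p\,w(\widetilde F(x)).
\]
Write $I=I_1+I_2$, where $I_1$ collects the terms for which $x$ is good and $r(\widetilde F(x))\geq\delta$. The integral of $r^{-p}$ over $q_0\cap\{r<\delta\}$ is $\frac{n}{n-p}\delta^{n-p}$. So \eqref{eq:masses}, the density bounds and the independence of unlinked good vertices give
\begin{gather*}
\mathbb E I_1\leq C_1\beta K,\qquad \Var I_1\leq C_1^2\epsilon\delta^{-2p}K^2,\\
\mathbb E I_2\leq C_1K\Big(\frac{n}{n-p}\,\delta^{n-p}+\eta L^n\beta\Big).
\end{gather*}
By the inequalities of Chebyshev and Markov,
\begin{equation}\label{eq:failure}
\mathbb P(I>3C_1\beta K)\leq\frac{\epsilon}{\delta^{2p}\beta^2}+\frac{n\,\delta^{n-p}}{(n-p)\beta}+\eta L^n .
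\end{equation}

\smallskip\noindent\textbf{All cubes at once.}
The event in \eqref{eq:failure} is empty for all but finitely many $q'$. It depends only on the variables $\xi_{q,i}$ with $q$ within distance $3^n+1$ of $q_0$. It is therefore mutually independent of all but $d=C(n)\lambda^n$ of the other events.

Choose $\delta$, then $\epsilon$ (which fixes $L$), and then $\eta$, so that the right-hand side of \eqref{eq:failure} is at most $1/(4d)$. By the local lemma, some outcome has $\load(F',\rho')\leq3C_1(6\lambda)^p\beta K$. This is (3) for a suitable $C_0$.
\end{proof}

\section{Regular maps to cones on carpets}\label{sec:regular}

In this section we iterate Proposition~\ref{prop:refine} to prove Theorems~\ref{thm:regular} and~\ref{thm:confdim}.

\begin{definition}\label{def:carpet}
Let $\lambda,b$ be positive integers with $2b<\lambda$. Divide $[0,1]^n$ into $\lambda^n$ equal closed cubes and retain the $B=\lambda^n-(\lambda-2b)^n$ cubes in the outer $b$ layers. Repeat inside each retained cube. The \emph{carpet} $S(n,\lambda,b)$ is the set of points which lie in a retained cube of every generation.
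\end{definition}

This self-similar set satisfies the open set condition, so it is Ahlfors regular of dimension $Q=\log B/\log\lambda<n$. It contains the boundary of every retained cube. In particular it contains a segment, so its conformal dimension lies in $[1,Q]$. By induction on $k$, a point $z\in[0,1]^n$ lies in a retained cube of generation $k$ whenever
\begin{equation}\label{eq:retained}
\dist(\lambda^jz,\Sigma)\leq b/\lambda\qquad\text{for }0\leq j<k .
\end{equation}

\subsection*{Step 1: the recursion}
For an integer $\lambda$, put
\[
C_*=C_0(1+3^n\Delta),\qquad \tau=2C_*\lambda^{p-n},\qquad b=\lceil2\tau\lambda\rceil .
\]
Let $\lambda$ be any integer large enough that $\lambda\geq6C_0+2$, $\tau\leq1/2$ and $2b<\lambda$. Since $p>n-1$, we have $\tau\lambda\geq2C_0$. Also
\begin{equation}\label{eq:B}
B\leq2nb\lambda^{n-1}\leq12nC_*\lambda^p .
\end{equation}
Fix $K\geq\max\{2,K_0\}$, with $K_0$ as in Proposition~\ref{prop:refine}.

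We construct sets $V=V_1\supset V_2\supset\cdots$, bounded maps $F_k:V_k\to\R^n$ and weights $\rho_k$ on $V_k$ such that
\begin{equation}\label{eq:invariant}
DF_k\leq\rho_k,\qquad\load(F_k,\rho_k)\leq K .
\end{equation}
Let $F_1$ be the constant map with value $(2C_0,\dots,2C_0)$, and let $\rho_1$ be the indicator function of a base vertex $o$.

Given stage $k$, set $V_{k+1}=\{x\in V_k:\rho_k(x)<1\}$. For $x\in V_{k+1}$, put $\rho(x)=1$ if $x$ has a neighbour $y\in V_k\setminus V_{k+1}$, and $\rho(x)=\rho_k(x)$ otherwise. In the first case $|F_k(x)-F_k(y)|<1$. By \eqref{eq:invariant}, at most $K$ vertices of $V_k\setminus V_{k+1}$ are mapped to any one unit cube. Hence
\[
\load(F_k|_{V_{k+1}},\rho)\leq(1+3^n\Delta)K .
\]
Apply Proposition~\ref{prop:refine} to this pair, with $(1+3^n\Delta)K$ in place of $K$. By the choice of $\tau$, it gives $F_{k+1}=F'$ and $\rho'$ with $\load(F_{k+1},\rho')\leq K/2$.

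Now choose any weight $\sigma_{k+1}$ on $V_{k+1}$ with
\begin{equation}\label{eq:spare}
\load(F_{k+1},\sigma_{k+1})\leq1,
\end{equation}
and set $\rho_{k+1}=\max\{\rho',\sigma_{k+1}\}$. Then \eqref{eq:invariant} holds at stage $k+1$. For the present section one can take $\sigma_{k+1}=0$; other choices are needed in Section~\ref{sec:coarse}.

\subsection*{Step 2: the map}
Define the \emph{level} of a vertex by $\ell(x)=\sup\{k:x\in V_k\}$. If $\ell(y)=k$ and $x\in V_{k+1}$ is adjacent to $y$, then $\rho_{k+1}(x)\geq1$, so $\ell(x)=k+1$. As $\ell(o)=1$ and $X$ is connected, $\ell$ is finite and $1$-Lipschitz. Set
\[
z(x)=\lambda^{-\ell(x)}F_{\ell(x)}(x),\qquad \Phi(x)=\big(z(x),\lambda^{-\ell(x)}\big)\in\HH^{n+1}.
\]

\begin{lemma}\label{lem:map}
For any choice of weights satisfying \eqref{eq:spare}, the following hold.
\begin{enumerate}
\item For $1\leq k\leq\ell(x)$, we have $|\lambda^kz(x)-F_k(x)|\leq2C_0$ and $\rho_k(x)\leq K(2\lambda)^{k-\ell(x)}$.
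\item The point $z(x)$ lies in a retained cube of generation $\ell(x)$.
\item For integers $j\leq k$, at most $8^nKB^{k-j}$ vertices $x$ of level $k$ have $z(x)$ in a given closed ball of radius $\lambda^{-j}$.
\item The map $\Phi$ is regular.
\end{enumerate}
For vertices of level at most $k$, statements (1)--(3) use only the first $k$ stages.
\end{lemma}
\begin{proof}
(1) Sum the inequalities $|\lambda^{-i-1}F_{i+1}(x)-\lambda^{-i}F_i(x)|\leq C_0\lambda^{-i}$ over $k\leq i<\ell(x)$. For the second estimate, use $\rho_{i+1}(x)\geq2\lambda\rho_i(x)$ and $\rho_{\ell(x)}(x)\leq K^{1/p}\leq K$.

(2) By (1) with $k=1$, we have $\lambda z(x)\in[0,4C_0]^n$. So $z(x)\in[0,1]^n$, and the inequality in \eqref{eq:retained} holds for $j=0$. For $1\leq j<\ell(x)$, the point $\lambda^jz(x)$ is within $2C_0/\lambda\leq\tau$ of $\lambda^{-1}F_{j+1}(x)$. It is therefore within $2\tau\leq b/\lambda$ of $\Sigma$.

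(3) A vertex of level $k$ has $\rho_k\geq1$. By \eqref{eq:invariant}, a closed cube of generation $k$ thus contains $z(x)$ for at most $2^nK$ such vertices. The ball meets at most $4^nB^{k-j}$ retained cubes of generation $k$. (For $j<0$, note that there are only $B^k$ in total.) Now apply (2).

(4) If $x\sim y$ and $k=\ell(x)\leq\ell(y)$, then $\ell(y)\leq k+1$, and
\[
\lambda^k|z(x)-z(y)|\leq DF_k(x)+2C_0\leq K+2C_0 .
\]
So $\Phi$ is Lipschitz. By (3), preimages of unit balls have bounded cardinality.
\end{proof}

\subsection*{Step 3: completing the proofs}

\begin{proof}[Proof of Theorem~\ref{thm:regular}]
If $\pcrit(X)<n$, then $n\geq2$ and some $p$ satisfies \eqref{eq:p}. Lemma~\ref{lem:map}(4) gives the map. The necessity of $\pcrit(X)<\infty$ is contained in Theorem~\ref{thm:known}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:confdim}]
Theorem~\ref{thm:known} shows that $\pcrit(X)$ is at most the infimum. For the reverse inequality, assume $\pcrit(X)<\infty$ and let $n=\lfloor\pcrit(X)\rfloor+1$. Then \eqref{eq:p} allows $p$ arbitrarily close to $\pcrit(X)$.

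By Lemma~\ref{lem:map}(2), $\Phi$ is at bounded distance from a map into $S\times(0,1]$, where $S=S(n,\lambda,b)$. So $X$ regularly embeds in $\Cone(S)$. By \eqref{eq:B},
\[
1\leq\Confdim(S)\leq p+\frac{\log(12nC_*)}{\log\lambda}.
\]
Since $C_*$ does not depend on $\lambda$, we may let $\lambda\to\infty$ and then $p\to\pcrit(X)$.
\end{proof}

\section{Coarse embeddings}\label{sec:coarse}

The goal of this section is to prove Theorems~\ref{thm:coarse} and~\ref{thm:groups}. The first lemma gives both the necessity of vanishing capacity and its validity for groups.

\begin{lemma}\label{lem:capacity}
Let $\Phi=(z,t):V\to\HH^{n+1}$ be Lipschitz. Suppose there are $C$ and $Q\geq1$ such that, for all $a\in\R^n$ and $0<s\leq R$,
\begin{equation}\label{eq:count}
|\{v:|z(v)-a|\leq R,\ s/2<t(v)\leq s\}|\leq C(R/s)^Q .
\end{equation}
Then for every $p>Q$, $\capa_p(x,y)\to0$ uniformly as $d(\Phi x,\Phi y)\to\infty$.
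\end{lemma}
\begin{proof}
In this proof $C'$ denotes constants independent of $x,y$. Assume $t(x)\leq t(y)$, and put
\[
u(v)=\max\{|z(v)-z(x)|,t(v)\},\qquad H=\log(u(y)/u(x)).
\]
Then $d(\Phi x,\Phi y)\leq2H+C'$, so we may assume $H\geq1$. Let $g$ be the truncation of $1-H^{-1}\log(u/u(x))$ to $[0,1]$, so that $g(x)=1$ and $g(y)=0$.

Since $\Phi$ is Lipschitz, $|u(v)-u(v')|\leq C'\min\{t(v),t(v')\}$ for $v\sim v'$. Hence $D(\log u)\leq C't/u\leq C'$. By \eqref{eq:count}, the sum of $(t/u)^p$ over any shell $\{e^{i-1}<u\leq e^i\}$ is at most $C'\sum_{l\geq0}2^{l(Q-p)}$. The function $Dg$ is non-zero on at most $H+C'$ shells. Therefore $\cE(g)\leq C'H^{1-p}$.
\end{proof}

\begin{proposition}\label{prop:coarse}
Suppose that $n\geq 2$ and $p$ satisfy \eqref{eq:p}, and that $X$ has vanishing $p$-capacity. Then $X$ coarsely embeds in $\HH^{2n+1}$.
\end{proposition}

The map $\Phi$ of Section~\ref{sec:regular} may send distant vertices to nearby points. We separate such pairs by a second map $z':V\to\R^n$, built from functions of very small energy. The weights $\sigma_k$ record the gradients of these functions while $\Phi$ is being constructed, so that adding $z'$ preserves the Lipschitz property.

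We use the notation of Section~\ref{sec:regular}. In Step 2 we impose one more lower bound on $\lambda$, depending only on $n,p,\Delta$.

\subsection*{Step 1: choosing the weights}
For $m\geq1$ let $N_m=(m+1)(8^nK)^2B^m$. Choose a strictly increasing sequence of integers $t_m>m$ with
\begin{equation}\label{eq:tm}
2^{t_m}>2^{m+1}N_mB\,(2B)^m .
\end{equation}
For distinct $x,y$ fix $g_{xy}:V\to[0,1]$ with $g_{xy}(x)=1$, $g_{xy}(y)=0$ and $\cE(g_{xy})\leq2\capa_p(x,y)$. By hypothesis, there are $R_m\geq1$ such that
\begin{equation}\label{eq:Rm}
\|Dg_{xy}\|_p\leq\frac{2^{-m}(4\lambda)^{-t_m}}{N_mB^{t_m+2}}\qquad\text{whenever }d_X(x,y)\geq R_m .
\end{equation}

A \emph{collision} of \emph{type} $m$ and \emph{level} $k$ is a triple $P=(x,y,m)$ with
\[
d_X(x,y)\geq R_m,\qquad k-m\leq\ell(y)\leq\ell(x)=k,\qquad|z(x)-z(y)|\leq\lambda^{m-k}.
\]
Write $x_P=x$, $y_P=y$ and $g_P=g_{xy}$. The collisions of level $k$ are determined by the first $k$ stages of the recursion. Applying Lemma~\ref{lem:map}(3) first to $x$ and then to $y$, we see that for $j\leq k$ and $a\in\R^n$,
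\begin{equation}\label{eq:collisions}
|\{P\text{ of type }m\text{ and level }k:|z(x_P)-a|\leq\lambda^{-j}\}|\leq N_mB^{k-j}.
\end{equation}

Run the recursion with
\begin{equation}\label{eq:sigma}
\sigma_{k+1}(v)=\sum_{m\geq1}(4\lambda)^{t_m}\sum_PDg_P(v),
\end{equation}
where the inner sum is over the collisions of type $m$ and level $k$ satisfying
\[
|z(x_P)-\lambda^{-k-1}F_{k+1}(v)|\leq\lambda^{t_m+1-k}.
\]
As $F_{k+1}(v)$ ranges over a unit cube, at most $N_mB^{t_m+2}$ collisions of type $m$ occur, by \eqref{eq:collisions}. So \eqref{eq:Rm} and Minkowski's inequality give \eqref{eq:spare}. This fixes $F_k$, $\rho_k$, $\ell$ and $z$.

It is convenient to define $F_j(v)$ for all $j\in\Z$ and $v\in V$. Put $F_j=\lambda^{j-1}F_1$ for $j<1$, and $F_j(v)=\lambda^jz(v)$ for $j>\ell(v)$. Then for every $j\in\Z$,
\begin{equation}\label{eq:track}
|\lambda^{-1}F_{j+1}-F_j|\leq C_0,\qquad|\lambda^jz-F_j|\leq2C_0 .
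\end{equation}

\subsection*{Step 2: resolving collisions}
Fix a finite set $\cP$ of collisions. In order of increasing $j\in\Z$ we construct maps $H_j:V\to[0,3^n]^n$, all but finitely many of them zero. Put
\[
z'_j=\sum_{i\leq j}\lambda^{-i}H_i,\qquad z'=\sum_{i\in\Z}\lambda^{-i}H_i .
\]

A collision $P\in\cP$ of type $m$ and level $k$ becomes \emph{active} at time $k-t_m$. If it is active at time $j$ and
\[
|z'_j(x_P)-z'_j(y_P)|\geq3^{n+1}\lambda^{-j-1},
\]
then it is \emph{resolved} at time $j$ and is never active again. Otherwise it remains active at time $j+1$. Its \emph{cost} at time $j$ is
\[
\frac{(2B)^{\,j-k+t_m}}{2^{m+1}N_mB^{t_m+1}} .
\]
Let $\cP_{j,q}$ be the set of collisions $P$ which are active at time $j$ and have $F_j(x_P)$ in the unit cube $q$. We maintain the following property:
\begin{equation}\label{eq:cost}
\text{each set }\cP_{j,q}\text{ has total cost at most }1\text{ at time }j .
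\end{equation}
This holds before any collision becomes active, and at those times we set $H_j=0$.

Assume \eqref{eq:cost} at time $j$. By \eqref{eq:tm}, every active collision of type $m$ and level $k$ satisfies
\begin{equation}\label{eq:window}
k-t_m\leq j<k-m .
\end{equation}
In particular, $|F_j(x_P)-F_j(y_P)|\leq4C_0+1$ by \eqref{eq:track}.

Let $\zeta:\R^n\to[0,1]^n$ apply $s\mapsto2\dist(s,\Z)$ to each coordinate. Choose independent uniform points $\xi_P\in[0,1]^n$ for the active collisions, and set
\[
H_j(v)=\sum_q\psi_q(F_j(v))\;\zeta\Big(\sum_{P\in\cP_{j,q}}g_P(v)\,\xi_P\Big).
\]
Let $P\in\cP_{j,q}$ and condition on all variables except $\xi_P$. Then $H_j(y_P)$ is fixed, because $g_P(y_P)=0$. On the other hand $g_P(x_P)=\psi_q(F_j(x_P))=1$, so $H_j(x_P)$ is uniform on a translate of $[0,1]^n$. Hence $P$ is unresolved with probability at most $(2\cdot3^{n+1}/\lambda)^n$.

Which members of $\cP_{j,q}$ are resolved depends only on the variables attached to cubes within distance $4C_0+2$ of $q$. Markov's inequality and the local lemma therefore give $C_2=C_2(n,p)$ and an outcome with the following property: for every $q$, the unresolved members of $\cP_{j,q}$ have total cost at most $C_2\lambda^{-n}$. Fix this outcome.

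Now consider a set $\cP_{j+1,q}$. By \eqref{eq:track}, those members which were already active come from at most $(2C_0+2)^n$ of the sets $\cP_{j,q'}$. Their total cost at time $j+1$ is at most $(2C_0+2)^n\cdot2B\cdot C_2\lambda^{-n}$. By \eqref{eq:B} and $p<n$, this is at most $1/2$ if $\lambda$ was chosen large enough in terms of $n,p,\Delta$.

The newly active members of type $m$ have level $j+1+t_m$, and their points $z(x_P)$ lie in a ball of radius $\lambda^{-j}$. By \eqref{eq:collisions}, their total cost is at most $2^{-m-1}$. Summing over $m\geq1$ proves \eqref{eq:cost} at time $j+1$.

By \eqref{eq:window}, each $P\in\cP$ of type $m$ and level $k$ is resolved at some time $j\leq k-m-1$. The later terms change $z'_j(x_P)-z'_j(y_P)$ by at most $2\cdot3^n\lambda^{-j-1}$. Thus
\begin{equation}\label{eq:separated}
|z'(x_P)-z'(y_P)|\geq\lambda^{-j-1}\geq\lambda^{m-k}.
\end{equation}

\subsection*{Step 3: the Lipschitz estimate}
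Let $v\sim v'$ with $l=\ell(v)\leq\ell(v')$. We show that
\begin{equation}\label{eq:lip}
|z'(v)-z'(v')|\leq C_3\lambda^{-l},
\end{equation}
where $C_3$ is independent of the edge and of $\cP$. The terms with $j\geq l$ contribute at most $2\cdot3^n\lambda^{-l}$. For $j<l$ we have
\begin{equation}\label{eq:Hj}
|H_j(v)-H_j(v')|\leq2\cdot3^n|F_j(v)-F_j(v')|+2\sum_{q:\,F_j(v)\in q^+}\ \sum_{P\in\cP_{j,q}}Dg_P(v).
\end{equation}
Here $|F_j(v)-F_j(v')|\leq K(2\lambda)^{j-l}$. For $j\geq1$ this follows from \eqref{eq:invariant} and Lemma~\ref{lem:map}(1), and for $j<1$ the map $F_j$ is constant.

Let $s_{m,k}$ be the part of the double sum in \eqref{eq:Hj} coming from collisions of type $m$ and level $k$. It vanishes unless $j<k\leq j+t_m$. Each collision $P$ occurring in it has $|F_j(x_P)-F_j(v)|\leq2$, so \eqref{eq:track} gives
\[
|z(x_P)-\lambda^{-k-1}F_{k+1}(v)|\leq(6C_0+2)\lambda^{-j}\leq\lambda^{t_m+1-k}.
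\]
If $k<l$, then $v\in V_{k+1}$ and all these collisions occur in \eqref{eq:sigma}. Hence
\[
s_{m,k}\leq(4\lambda)^{-t_m}\rho_{k+1}(v)\leq(4\lambda)^{-t_m}K(2\lambda)^{k+1-l}.
\]
If $k\geq l$, then \eqref{eq:collisions} and \eqref{eq:Rm} give $s_{m,k}\leq(4\lambda)^{-t_m}$, so the same final bound holds. Since $k\leq j+t_m$, in both cases
\[
s_{m,k}\leq2^{-t_m}K(2\lambda)^{j+1-l}.
\]

For each $m$ there are at most $t_m$ relevant values of $k$, and $\sum_mt_m2^{-t_m}\leq2$. So \eqref{eq:Hj} is at most a fixed multiple of $(2\lambda)^{j-l}$. Multiplying by $\lambda^{-j}$ and summing over $j<l$ gives \eqref{eq:lip}.

\subsection*{Step 4: completing the proofs}

\begin{proof}[Proof of Proposition~\ref{prop:coarse}]
Exhaust the countable set of collisions by finite sets $\cP$, and translate the resulting maps so that $z'(o)=0$. By \eqref{eq:lip} they are pointwise bounded. A subsequential limit $z'$ satisfies \eqref{eq:lip}, and satisfies \eqref{eq:separated} for every collision. Define
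\[
\Psi(x)=\big(z(x),z'(x),\lambda^{-\ell(x)}\big)\in\HH^{2n+1}.
\]
This map is Lipschitz by Lemma~\ref{lem:map}(4) and \eqref{eq:lip}.

Suppose that $d_X(x,y)\geq R_m$ and $\ell(y)\leq\ell(x)=k$. Then either $\ell(y)<k-m$, or $|z(x)-z(y)|>\lambda^{m-k}$, or $(x,y,m)$ is a collision and $|z'(x)-z'(y)|\geq\lambda^{m-k}$. The open hyperbolic ball of radius $R$ about a point of height $t$ contains only points of height less than $e^Rt$ and horizontal displacement less than $e^Rt$. So in each case $d(\Psi x,\Psi y)\geq m\log\lambda$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:coarse}]
A coarse embedding $X\to\HH^{n+1}$ is regular. Hence $\pcrit(X)\leq n$, and \eqref{eq:count} holds with $Q=n$. By Lemma~\ref{lem:capacity}, $X$ has vanishing $p$-capacity for all $p>n$. Conversely, suppose that $X$ has vanishing $p$-capacity and that $\pcrit(X),p<n$. Increase $p$ until \eqref{eq:p} holds, and apply Proposition~\ref{prop:coarse}.
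\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:groups}]
Every hyperbolic group embeds quasi-isometrically in a real hyperbolic space \cite{BS00}, and every real hyperbolic space has a cocompact lattice. So (3) and (4) are equivalent. Clearly (3) implies (2), and (2) implies (1) by Theorem~\ref{thm:known}.

Let $X$ be a Cayley graph of $G$, and suppose that $\pcrit(X)<n$. Section~\ref{sec:regular} gives a regular map $\Phi:X\to\HH^{n+1}$. By Lemma~\ref{lem:map}(3), it satisfies \eqref{eq:count} with $Q=\log B/\log\lambda<n$. Choose a new exponent $p$ with
\[
\max\{Q,\pcrit(X),n-1\}<p<n .
\]
By Lemma~\ref{lem:capacity}, for every $\epsilon>0$ the set $\{g\neq1:\capa_p(1,g)\geq\epsilon\}$ has bounded image under $\Phi$. Since $\Phi$ is regular, this set is finite. As $\capa_p(x,y)=\capa_p(1,x^{-1}y)$, the graph $X$ has vanishing $p$-capacity. Proposition~\ref{prop:coarse} now gives a coarse embedding in $\HH^{2n+1}$.
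\end{proof}

\section{Actions with finite critical exponent}\label{sec:actions}

An orbit map as in Theorem~\ref{thm:action} is Lipschitz, and the preimage of any $R$-ball lies in a translate of $\{g:d(o,go)\leq2R\}$. So Theorem~\ref{thm:action} follows from Theorem~\ref{thm:groups} and the next proposition.

\begin{proposition}
Let $Y$ be a geodesic Gromov hyperbolic space and $\Phi:V\to Y$ a Lipschitz map. Suppose that $|\Phi^{-1}(B_Y(w,R))|\leq Ce^{aR}$ for all $w\in Y$ and $R\geq0$. Then $\pcrit(X)<\infty$.
\end{proposition}
\begin{proof}
Let $\delta$ be a hyperbolicity constant for the Gromov product inequality in $Y$. Fix $\epsilon>0$ with $e^{\epsilon\delta}\leq\sqrt2$, and fix $p>\max\{1,a/\epsilon\}$. We show that $\pcrit(X)\leq2p$.

Let $W\subset V$ be finite with $|W|\geq2$, and let $\mu$ be the uniform probability measure on $W$. Choose $w\in Y$ minimising $\int d_Y(w,\Phi y)\,d\mu(y)$ to within $1$, and put $R_0=4\delta+4$. For each $x\in V$, the set $\{y:(\Phi x|\Phi y)_w>R_0\}$ has measure at most $2/3$. Otherwise, moving $w$ a distance $R_0$ towards $\Phi x$ would lower the integral by at least $\frac23(R_0-2\delta)-\frac13R_0>1$.

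The usual chain construction of visual metrics gives a metric $d$ on $V$ with
\[
e^{\epsilon(R_0-(\Phi x|\Phi y)_w)}\leq d(x,y)\leq4e^{\epsilon(R_0-(\Phi x|\Phi y)_w)}\qquad(x\neq y).
\]
Write $B(x,r)$ for its open balls. The ball $B(x,1)$ is either $\{x\}$ or a subset of the set considered above, so $\mu(B(x,1))\leq2/3$. The function $\omega(x)=\max_{y\sim x}d(x,y)$ is at most a fixed multiple of $e^{-\epsilon d_Y(w,\Phi x)}$. Hence the measure $\nu=\omega^p$ has total mass at most a constant $A$ independent of $W$.

There is $x\in W$ with $\nu(B(x,s))\leq A\mu(B(x,3s))$ for all $s>0$. If not, choose a ball violating this at each point of $W$, and pass to a disjoint subfamily whose triples cover $W$; this gives $\nu(V)>A$. Fix such an $x$, and put $a_i=\mu(B(x,6^{-i}))\in[1/|W|,1]$.

For $i\geq1$, let $g_i$ be the truncation of $2-6^id(x,\cdot)$ to $[0,1]$. It equals $1$ on $B(x,6^{-i})$ and vanishes off $B(x,2\cdot6^{-i})$, so
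\[
\|\nabla g_i\|_{2p}^{2p}\leq\Delta\,6^{2pi}\,\nu\big(B(x,2\cdot6^{-i})\big)^2\leq\Delta A^26^{2pi}a_{i-1}^2 .
\]
By telescoping,
\[
\sum_{i\geq1}2^{-i}\log\frac{6^{2pi}a_{i-1}^2}{a_i}=4p\log6+\log a_0\leq4p\log6 .
\]
So some $i\geq1$ satisfies $\|\nabla g_i\|_{2p}^{2p}\leq\Delta A^26^{4p}a_i$. We also have $\mu(g_i=1)\geq a_i$ and $\mu(g_i=0)\geq1/3$. Hence $\int|g_i-c|^{2p}d\mu\geq4^{-p}a_i/3$ for every $c\in\R$.

Every subgraph $\Gamma$ with vertex set $W$ therefore satisfies
\[
h^{2p}(\Gamma)^{2p}\leq3\cdot4^p\,6^{4p}\Delta A^2/|W| ,
\]
and so $\Lambda_X^{2p}(r)\lesssim r^{1-1/(2p)}$.
\end{proof}

\end{document}
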